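\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\widetilde X}
\newcommand{\Po}{\mathrm{Po}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cyc}{cr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\df}{def}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Phase transition in the subgroups of random fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fundamental group of the random $2$-complex in which each triangle is present with probability $c/n$, and show that its subgroup structure undergoes a phase transition at $c_2\approx2.754$, the threshold for giant $2$-cycles. For $c<c_2$ the group is locally indicable, coherent and virtually free-by-cyclic. For $c>c_2$ it is neither locally indicable nor virtually free-by-cyclic, and for $c_2<c<3.35$ it is incoherent.

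At the same point, the largest connected subcomplex with vanishing first rational cohomology jumps from $O(n)$ to $\Omega(n^2)$ edges. We also prove that the group is cubulated, and hence linear and residually finite, for all $c<3.35$, whereas for large constant $c$ it has an infinite subgroup with property~(T).
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The binomial random graph acquires a giant component at $p=1/n$ and becomes connected at $p=\log n/n$~\cite{ER}. Linial and Meshulam~\cite{LM} found a $2$-dimensional version of the second event: if triangles are attached to the complete graph independently with probability $p$, then the first cohomology group over $\mathbb F_2$ vanishes at $p=2\log n/n$. This has been extended to higher dimensions~\cite{MW}, to integer homology~\cite{LuP,NP}, and, by Cooley, Del Giudice, Kang and Spr\"ussel~\cite{CDKS}, to complexes generated by non-uniform hypergraphs.

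The first event has two known counterparts, both in the range $p=c/n$. Collapsibility is lost at $c=\gamma_2\approx2.455$~\cite{ALLM,AL16}. Giant $2$-cycles appear at $c=c_2\approx2.754$~\cite{AL15,LP}, and from then on a positive proportion of all $3$-cycles of the graph are rationally null-homologous~\cite{LP}.

First cohomology sees only the abelianisation of the fundamental group, and much less is known about the group itself. It is non-trivial and hyperbolic for $p\le n^{-1/2-\eps}$~\cite{BHK}, and it acquires property~(T) at $p=2\log n/n$~\cite{HKP21}. For $p=c/n$ it has cohomological dimension at most two~\cite{CF}. Newman~\cite{N} showed that it is free for $c<\gamma_2$ and not free for $c>c_2$, and asked what the group is in between. To the best of our knowledge, there was no $c>\gamma_2$ for which it was known whether the group is coherent, linear or residually finite.

Such questions have been answered for random groups with a fixed number of long relators. These are coherent and embed in virtually free-by-cyclic groups if their Euler characteristic is negative~\cite{KKW}, and are incoherent if it is positive~\cite{FLS}. They are also cubulated, by means of walls that join opposite edges of each $2$-cell~\cite{W04,OW}. Triangles have no opposite edges, so this construction does not apply to random $2$-complexes.

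In this paper we describe the group on both sides of $c_2$. It turns out that its subgroups change character exactly at $c_2$, although the Euler characteristic of the Linial--Meshulam complex stays negative until $c=3$.

\subsection{Model}
We use the $2$-dimensional case of the model in~\cite{CDKS}. Throughout, $c>0$ is a constant, and \emph{whp} means with probability tending to $1$ as $n\to\infty$.

\begin{definition}
Let $p_1=p_1(n)\in[0,1]$ be arbitrary. Select each pair in $[n]$ with probability $p_1$ and each triple with probability $p=c/n$, all independently. Let $\cG=\cG_c$ be the simplicial complex on $[n]$ generated by the selected sets, let $\cT$ be its set of triangles, and let $G=\pi_1(\cG)$.
\end{definition}

Whp $\cG$ is connected. For $p_1=1$ it is the Linial--Meshulam complex. Two constants appear in the results:
\[
c_2:=\frac{-\log y}{(1-y)^2}\approx2.7538,\qquad
c_*:=\min_{\lambda>0}\frac{\lambda}{\mathbb P(\Po(\lambda)\ge2)}\approx3.3509,
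\]
where $y$ is the root in $(0,1)$ of $3(1-y)+(1+2y)\log y=0$. The constant $c_*$ is the threshold for a $3$-core in a random graph.

\subsection{Main results}
A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\ZZ$. It is \emph{coherent} if each of its finitely generated subgroups is finitely presented. It is \emph{virtually free-by-cyclic} if some subgroup of finite index has a free normal subgroup, of any rank, with cyclic quotient.

\begin{thm}[Threshold]\label{thm:main}
The following statements hold whp.
\begin{enumerate}
\item If $c<c_2$, then $G$ is locally indicable, coherent and virtually free-by-cyclic. Indeed, a subgroup of finite index embeds in a group $F\rtimes\ZZ$ with $F$ free of finite rank.
\item If $c>c_2$, then $G$ is neither locally indicable nor virtually free-by-cyclic.
\item If $c_2<c<c_*$, then $G$ is not coherent.
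\end{enumerate}
\end{thm}

Thus $c_2/n$ is the sharp threshold for local indicability and for being virtually free-by-cyclic, and it is the point at which coherence is first lost. We do not prove that incoherence persists for $c\ge c_*$. The theorem neither decides nor depends on whether $G$ is free for $\gamma_2<c<c_2$.

Local indicability is destroyed by a giant component, in the sense of connectedness used in~\cite{CDKS}. A complex $Z$ is \emph{$\QQ$-cohomologically $1$-connected} if it is connected and $H^1(Z;\QQ)=0$. The cycles of $Z$ must bound \emph{within $Z$}, so this is stronger than being null-homologous in $\cG$.

\begin{thm}[Giant component]\label{thm:giant}
Whp the maximum number of edges in a $\QQ$-cohomologically $1$-connected subcomplex of $\cG$ is $O(n)$ if $c<c_2$, and $\Omega(n^2)$ if $c>c_2$.
\end{thm}

The third theorem is an ingredient of Theorem~\ref{thm:main}. It also shows that $G$ changes at least once more in the range $p=\Theta(1/n)$.

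\begin{thm}[Cubulation]\label{thm:cube}
There is a constant $C$ such that the following hold whp.
\begin{enumerate}
\item If $c<c_*$, then $G$ acts freely and cocompactly on a $\mathrm{CAT}(0)$ cube complex. Consequently it is virtually compact special, linear over $\ZZ$ and residually finite.
\item If $c>C$, then $G$ has an infinite subgroup with property~\textup{(T)}, and so admits no such action.
\end{enumerate}
\end{thm}

\subsection{Proof techniques}
The vertex links of $\cG$ have few short cycles. We absorb these into small simply connected pieces, called tiles, and obtain a negatively curved model of $\cG$ in which the links of the original vertices have large girth.

Below $c_2$ we show that sets of triangles span more edges than they have triangles, by a constant factor. This inequality lifts to every complex immersed in $\cG$, and gives Wise's negative immersions property~\cite{W22}.

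Above $c_2$ we choose a set of edges that maximises a supermodular function. Its optimality forces it to be quasirandom, to carry only $o(n^2)$ independent cocycles, and to have no small cocycles except ones that are constant on a large part of a link. Two rounds of sprinkling then kill all cohomology. Sprinkling was used to reduce the dimension of a cocycle space in~\cite{HKP17,LuP}, and our first round follows that idea.

For the cubulation we apply Sageev's construction~\cite{S95} to walls which cut off one corner of each tile that they meet. The difficulty is to stop a wall from winding around a vertex. The rule that prevents this comes from the order in which a link is dismantled by deleting vertices of degree at most two.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects basic properties of $\cG$ and the results that we quote. In Section~\ref{sec:main} we derive the main theorems from five lemmas, which are proved in Sections~\ref{sec:tiles}--\ref{sec:T}. Section~\ref{sec:conc} contains open problems. The counting arguments behind Section~\ref{sec:prelim} are in Appendix~\ref{app}.

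\section{Preliminaries}\label{sec:prelim}

\subsection{Sets of triangles}
Throughout, let
\[ g:=\lceil(\log n)^{1/4}\rceil . \]
We write $f_i(Z)$ for the number of $i$-cells of a complex $Z$, and $\cyc(J)$ for the cycle rank (first Betti number) of a graph $J$.

For a set $S$ of triangles, $V(S)$ and $E(S)$ are its sets of vertices and edges, and $\Gamma(S)$ is the bipartite incidence graph between $S$ and $E(S)$. We call $S$ \emph{strongly connected} if $\Gamma(S)$ is connected. An edge is \emph{free} in $S$ if it lies in exactly one triangle of $S$. The \emph{link} $\lk_S(v)$ is the graph whose vertices are the edges of $E(S)$ at $v$ and whose edges are the triangles of $S$ at $v$. Up to isolated vertices, $\lk_\cT(v)$ is a binomial random graph $G(n-1,c/n)$.

A \emph{wheel} with centre $v$ is a set of triangles that forms a cycle in the link of $v$. It is \emph{short} if it has fewer than $g$ triangles. A triangle is \emph{exceptional} if it lies in a strongly connected set $S\subseteq\cT$ such that $|S|\le g^3$ and $\Gamma(S)$ is not a tree.

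The next four lemmas are proved in Appendix~\ref{app}.

\begin{lem}\label{lem:local}
Whp the following hold.
\begin{enumerate}
\item Every strongly connected $S\subseteq\cT$ with $|S|\le g^3$ has $|V(S)|\ge|S|$. If moreover $S$ contains no tetrahedron boundary, then $\cyc\Gamma(S)\le2$, with equality only if $|S|\ge5$.
\item There are at most $n^{3/2}$ exceptional triangles and at most $n$ tetrahedron boundaries.
\item If $\deg(e)$ is the number of triangles containing $e$, then $\sum_e\deg(e)^2=O(n^2)$. In particular, any $x$ edges lie in $O(n\sqrt x)$ triangles in total.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:links}
For every $\sigma>0$ there is $\theta>0$ such that whp every link $\lk_\cT(v)$ has the following properties.
\begin{enumerate}
\item Every subgraph with $a$ vertices, where $g\le a\le\theta n$, has fewer than $(1+\sigma)a$ edges.
\item If $c\le3$, then every subgraph with $a$ vertices has at most $10a$ edges.
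\item If $c<c_*$, then no subgraph is a complete binary tree of height $\lfloor g/5\rfloor-4$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:small}
For every $\eta>0$ there are $\delta,M>0$ such that whp every strongly connected $S\subseteq\cT$ with $M\le|S|\le\delta n^2$ has at least $(1-\eta)|S|$ free edges and satisfies
\[ \cyc\Gamma(S)\le\sum\nolimits_v\cyc\lk_S(v)+\eta|S|. \]
\end{lem}

Let $\partial_S$ be the boundary map of $S$ over $\QQ$, and let $\nu(S)$ be the matching number of $\Gamma(S)$.

\begin{lem}\label{lem:rank}
Whp $\rank\partial_S\ge\nu(S)-o(n^2)$, uniformly over all $S\subseteq\cT$.
\end{lem}

Starting from $\cG$, delete one triangle of a tetrahedron boundary as long as there is one, and call the resulting complex $Y$. Then $\pi_1(Y)=G$. All deleted triangles are exceptional, and whp there are at most $n$ of them.

\subsection{Quoted results}

\begin{thm}[\cite{AL15,LP}]\label{thm:LP}
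Whp $\dim H_2(\cG_c;\QQ)$ is $o(n^2)$ if $c<c_2$, and $\Omega(n^2)$ if $c>c_2$.
\end{thm}

An \emph{immersion} of $2$-complexes is a locally injective combinatorial map.

\begin{thm}[Wise~\cite{W22}; see also~\cite{LW}]\label{thm:wise}
Let $Y$ be a finite connected $2$-complex, and consider all immersions $Z\to Y$ with $Z$ finite and connected.
\begin{enumerate}
\item If always $\chi(Z)\le0$ or $\pi_1(Z)=1$, then $\pi_1(Y)$ is locally indicable.
\item If there is $\eps>0$ such that $\chi(Z)\le-\eps f_2(Z)$ whenever $Z$ has a $2$-cell and no free edge, then $\pi_1(Y)$ is coherent.
\end{enumerate}
\end{thm}

\begin{thm}[Sageev~\cite{S95,S97}; see also~\cite{HrW}]\label{thm:sageev}
Let a hyperbolic group act freely and cocompactly on a connected locally finite graph. Consider an invariant family of bipartitions of the vertex set, with finitely many orbits. Suppose that for each bipartition, the set of edges between the two parts is quasiconvex and consists of finitely many orbits of its stabiliser. Then the group acts cocompactly on a $\mathrm{CAT}(0)$ cube complex. Moreover, the vertices of the graph map equivariantly to vertices of the cube complex, so that the combinatorial distance between the images of $x$ and $y$ is the number of bipartitions separating $x$ from $y$.
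\end{thm}

\begin{thm}[Agol~\cite{Ag13,Ag08}, Haglund--Wise~\cite{HaW}]\label{thm:agol}
A hyperbolic group that acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex is virtually compact special. Hence it is linear over $\ZZ$, residually finite, and virtually residually finite rationally solvable (RFRS).
\end{thm}

We write $b_2^{(2)}$ for the second $L^2$-Betti number.

\begin{thm}\label{thm:FLS}
Let $H$ be a finitely generated group of cohomological dimension at most two.
\begin{enumerate}
\item \textup{(Kielak--Linton~\cite{KL})} If $H$ is virtually free-by-cyclic, then $b_2^{(2)}(H)=0$. If in addition $H$ is hyperbolic and virtually compact special, then a subgroup of finite index embeds in some $F\rtimes\ZZ$ with $F$ free of finite rank.
\item \textup{(Fisher--Linton--S\'anchez-Peralta~\cite{FLS})} If $H$ is virtually RFRS, then $H$ is coherent if and only if $b_2^{(2)}(H)=0$, if and only if $H$ is virtually free-by-cyclic.
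\end{enumerate}
\end{thm}

Part (b) comes from a recent preprint. It is used only for the free-by-cyclic conclusions in Theorem~\ref{thm:main}(a), and for Theorem~\ref{thm:main}(c).

\section{Proofs of the main theorems}\label{sec:main}

\subsection{Auxiliary results}
The first lemma holds for every $c$. Its first sentence is known~\cite{BHK,CF}, and we recover it from the model that is needed for the walls.

\begin{lem}\label{lem:geom}
Whp $G$ is torsion-free and hyperbolic, and has cohomological dimension at most two. Moreover, whp the following holds: if a connected subcomplex $Z\subseteq\cG$ has $f_2(Z)>f_1(Z)+n^{3/2}$, then $\pi_1(Z)$ has non-trivial image in $G$, and $b_2^{(2)}(G)>0$.
\end{lem}

\begin{lem}\label{lem:sub}
Let $c<c_2$. There is $\eps>0$ such that whp
\begin{enumerate}
\item every set $S$ of triangles of $Y$ satisfies $|S|\le(1-\eps)|E(S)|$;
\item if $Z\to Y$ is an immersion of a finite connected complex with a triangle and no free edge, then $\chi(Z)\le-\eps f_2(Z)/2$.
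\end{enumerate}
\end{lem}

\begin{lem}\label{lem:super}
Let $c>c_2$. There is $\kappa>0$ such that whp $\cG$ has a connected subcomplex $Z$ with $H_1(Z;\QQ)=0$ and $f_2(Z)\ge f_1(Z)+\kappa n^2$.
\end{lem}

\begin{lem}\label{lem:walls}
If $c<c_*$, then whp $G$ acts freely and cocompactly on a $\mathrm{CAT}(0)$ cube complex.
\end{lem}

\begin{lem}\label{lem:T}
If $c$ is sufficiently large, then whp $\cG$ has a connected subcomplex $Z$ such that $\pi_1(Z)$ has property~\textup{(T)} and $f_2(Z)\ge f_1(Z)+n^2$.
\end{lem}

\subsection{Proof of Theorem~\ref{thm:cube}}
Part (a) follows from Lemmas~\ref{lem:geom} and~\ref{lem:walls} and Theorem~\ref{thm:agol}. For (b), take $Z$ from Lemma~\ref{lem:T}. The image of $\pi_1(Z)$ in $G$ has property~(T). By Lemma~\ref{lem:geom} it is non-trivial and torsion-free, hence infinite. A group with property~(T) has a fixed point whenever it acts on a finite-dimensional $\mathrm{CAT}(0)$ cube complex~\cite{NR}.\qed

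\subsection{Proof of Theorem~\ref{thm:main}}
(a) Coherence follows from Lemma~\ref{lem:sub}(b) and Theorem~\ref{thm:wise}(b). Given a finite connected complex immersed in $Y$, collapse free edges for as long as possible. The result is a graph or has negative Euler characteristic. Hence $G$ is locally indicable by Theorem~\ref{thm:wise}(a). Since $c_2<c_*$, the group is virtually compact special and virtually RFRS, and the remaining statements follow from Theorem~\ref{thm:FLS}.

(b) Take $Z$ from Lemma~\ref{lem:super}. The image of $\pi_1(Z)$ in $G$ is finitely generated, has finite abelianisation, and is non-trivial by Lemma~\ref{lem:geom}. So $G$ is not locally indicable. The same lemma gives $b_2^{(2)}(G)>0$, so $G$ is not virtually free-by-cyclic by Theorem~\ref{thm:FLS}(a).

(c) Here $G$ is virtually RFRS and $b_2^{(2)}(G)>0$, so Theorem~\ref{thm:FLS}(b) applies.\qed

\subsection{Proof of Theorem~\ref{thm:giant}}
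If $c<c_2$ and $H^1(Z;\QQ)=0$, then Lemma~\ref{lem:sub}(a) gives
\[ f_1(Z)-n\le f_2(Z)\le(1-\eps)f_1(Z)+n, \]
so $f_1(Z)\le2n/\eps$. If $c>c_2$, the complex in Lemma~\ref{lem:super} has $\Omega(n^2)$ triangles, and hence $\Omega(n^2)$ edges by Lemma~\ref{lem:local}(c).\qed

\section{A negatively curved model: proof of Lemma~\ref{lem:geom}}\label{sec:tiles}

We assume the conclusions of Lemma~\ref{lem:local}. Suppose that the triangles of $Y$ are partitioned into sets called \emph{tiles}. For a vertex $v$, let $L_v$ be the bipartite graph whose nodes are the edges of $Y$ at $v$ and the tiles containing $v$, with $e$ adjacent to $T$ if $e\in E(T)$.

\begin{lem}\label{lem:tiles}
There is a partition into tiles such that
\begin{enumerate}
\item each tile is strongly connected, has fewer than $2g$ triangles, and generates a simply connected complex;
\item each tile is a single triangle or contains a short wheel;
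\item each $L_v$ has girth at least $2g$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\df(T)=|T|+2-|V(T)|$. We start with single triangles and merge tiles. We maintain (a), and also that each tile is a triangle ($\df=0$), a short wheel ($\df=1$), or a set with $\df=2$ that contains a short wheel.

Suppose that some $L_v$ has a cycle $T_1,e_1,\dots,T_k,e_k$ with $k<g$, and replace the $T_i$ by their union $T$. It is strongly connected and $|T|\le g^3$, so $\df(T)\le2$. The vertex $v$ lies in all $k$ tiles, and the other end of each $e_i$ lies in two of them. Hence $|V(T)|\le\sum_i|V(T_i)|-(2k-1)$, that is,
\[ \df(T)\ge1+\sum\nolimits_i\df(T_i). \]
If all $T_i$ are triangles, then $T$ is a short wheel. Otherwise one $T_i$ is a short wheel, the others are triangles, and equality holds. Then $|T|<2g$, and the $T_i$ share no vertices apart from those just counted. So each $T_i$ meets the union of its predecessors in a connected subcomplex, and $T$ generates a simply connected complex by van Kampen's theorem.

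Each merger reduces the number of tiles, so eventually (c) holds.
\end{proof}

Fix such a partition. For each tile $T$ and each pair in $V(T)$ that is not in $E(T)$, add a new \emph{private} edge joining that pair, even if it is parallel to an existing edge. Together with $E(T)$, these edges form a complete graph $K_T$. Let $\Lambda$ be the $1$-skeleton of $Y$ together with all private edges, and let $X$ be obtained from $\Lambda$ by attaching a cone over each $K_T$.

Collapsing the private edges leaves a cone over each graph $E(T)$. By Lemma~\ref{lem:tiles}(a), this cone kills the same loops as the triangles of $T$. Hence $\pi_1(X)=G$.

From now on, \emph{vertex} and \emph{edge} refer to $\Lambda$ or its lift to the universal cover $\tX$. We also use the word tile for a cone over $K_T$ and for its lifts. The $2$-cells of $X$ are called \emph{sectors}, and each has an edge as its \emph{base}.

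Make each sector an isosceles hyperbolic triangle with angle $2\pi/3$ at the cone point and angles $\pi/g$ at the base. The three sectors over a $3$-cycle of $K_T$ then form an equilateral hyperbolic triangle with angles $2\pi/g$. The link of a cone point is a simple graph with arcs of length $2\pi/3$. The link of a vertex $v$ is $L_v$ with some leaves attached, and its arcs have length $\pi/g$. So no link has a cycle shorter than $2\pi$, and $\tX$ is $\mathrm{CAT}(-1)$~\cite[Chapters II.4 and II.5]{BH}.

\begin{proof}[Proof of Lemma~\ref{lem:geom}]
The first sentence holds because $X$ is a finite $2$-complex with $\mathrm{CAT}(-1)$ universal cover.

Let $S$ be the set of non-exceptional triangles of $Z$, so that $|S|>|E(S)|$. Each member of $S$ is a tile by itself, and hence appears in $X$ as a subdivided triangle. Thus $S$ supports a non-zero $2$-cycle of $X$. If $\pi_1(Z)$ had trivial image in $G$, this cycle would lift to the contractible $2$-complex $\tX$, which is impossible.

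Similarly, the boundary map $\ell^2(G)^S\to\ell^2(G)^{E(S)}$ on the lifts of $S$ has a kernel of von Neumann dimension at least $|S|-|E(S)|>0$. Since $X$ is aspherical and has no $3$-cells, $b_2^{(2)}(G)>0$.
\end{proof}

\section{Subcritical case: proof of Lemma~\ref{lem:sub}}\label{sec:sub}

A vertex of small degree in an immersed complex without free edges is the centre of a short wheel. We therefore count short wheels as if they were additional triangles. Let $w(S)$ be the number of short wheels contained in $S$.

\begin{lem}\label{lem:hall}
Let $c<c_2$. There is $\eps>0$ such that whp every set $S$ of triangles of $Y$ satisfies
\[ |S|+w(S)\le(1-\eps)|E(S)|. \]
\end{lem}

\begin{proof}
We may assume that $S$ is strongly connected. Put $m=|S|$, and take $\delta$ from Lemma~\ref{lem:small} with $\eta=1/160$.

\emph{Case 1: $m\le g^3$.} Let $r=\cyc\Gamma(S)\le2$. Then $|E(S)|=2m+1-r$ and $w(S)\le2^r-1$. Since $m\ge3$ if $r=1$ and $m\ge5$ if $r=2$, we get $m+w(S)\le\frac89|E(S)|$.

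Suppose from now on that $m>g^3$. Walking around a spanning tree, we can cover $S$ by $\lceil2m/g\rceil$ strongly connected sets of size at most $g$. By Lemma~\ref{lem:local}(a), each of them shares triangles with at most three short wheels. So $w(S)=o(m)$, and it suffices to bound $|E(S)|/m$ below by a constant greater than $1$.

\emph{Case 2: $g^3<m\le\delta n^2$.} Let $u\ge(1-\eta)m$ be the number of free edges, and let $m'$ be the number of triangles with at most one free edge. If $m'\le m/4$, then $|E(S)|\ge2(m-m')\ge3m/2$. Otherwise, note that each of these $m'$ triangles joins two non-free edges in some link. Lemma~\ref{lem:links}(b) gives $m'\le20(|E(S)|-u)$, so $|E(S)|\ge u+m/80\ge(1+\eta)m$.

\emph{Case 3: $m>\delta n^2$.} By Lemma~\ref{lem:local}(c) and Tur\'an's theorem, $S$ contains $\Omega(n^2)$ edge-disjoint triangles. By the triangle removal lemma~\cite{RS}, the graph $E(S)$ has at least $\beta n^3$ cycles of length three, for a constant $\beta>0$ independent of $S$. Fix $c'\in(c,c_2)$ and put $\eps_1=\beta(c'-c)/4$.

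Suppose that $\cG_c$ contains such a set with $|E(S)|\le m+\eps_1n^2$. We pass to $\cG_{c'}$ by adding each missing triangle independently with a probability that is at least $(c'-c)/n$. With conditional probability $1-o(1)$, at least $2\eps_1n^2$ new triangles have all their edges in $E(S)$, and then $\dim H_2(\cG_{c'};\QQ)\ge\eps_1n^2$. By Theorem~\ref{thm:LP}, whp there is therefore no such set. Since $|E(S)|\le n^2/2$, we obtain $m\le(1-2\eps_1)|E(S)|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sub}]
Part (a) is contained in Lemma~\ref{lem:hall}. For (b), let $Z'$ be the union of the triangles of $Z$. Since $Z$ is connected and $Z'$ is non-empty, $\chi(Z)\le\chi(Z')$.

For an edge, triangle or short wheel $x$ of $Y$, let $\mu(x)$ be the number of its lifts to $Z'$. By local injectivity, two lifts of $x$ that share an edge coincide. Hence $\mu$ does not decrease when we pass from a wheel to one of its triangles, or from a triangle to one of its edges. Let $S_j$ be the set of triangles with $\mu\ge j$, and let $w'$ be the total number of lifts of short wheels. Then
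\[
f_2(Z')+w'\le\sum_{j\ge1}\big(|S_j|+w(S_j)\big)\le(1-\eps)\sum_{j\ge1}|E(S_j)|\le(1-\eps)f_1(Z').
\]
Each link in $Z'$ has minimum degree at least two and embeds in a link of $Y$. So each vertex of $Z'$ lies in at least $g$ edges or is the centre of a lift of a short wheel. This gives $f_0(Z')\le w'+2f_1(Z')/g$. For large $n$ we conclude that
\[ \chi(Z')\le-(\eps-2/g)f_1(Z')\le-\eps f_2(Z')/2. \qedhere\]
\end{proof}

\section{Supercritical case: proof of Lemma~\ref{lem:super}}\label{sec:super}

Fix $c'\in(c_2,c)$, and let $\cT'$ be the set of triangles of $\cG_{c'}$. In this section the lemmas of Section~\ref{sec:prelim} are applied to $\cT'$. The remaining probability $(c-c')/n$ is kept for sprinkling.

\subsection{An optimal set of edges}
For $E\subseteq\binom{[n]}2$, let $t(E)$ be the number of triangles of $\cT'$ with all three edges in $E$, and put
\[ \Psi_s(E):=t(E)-s|E|. \]
This function is supermodular: $\Psi_s(E\cup E')+\Psi_s(E\cap E')\ge\Psi_s(E)+\Psi_s(E')$. By the defect form of Hall's theorem, Lemma~\ref{lem:rank} and Theorem~\ref{thm:LP}, there is a constant $\kappa>0$ such that whp
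\[
\max\Psi_1\ge|\cT'|-\nu(\cT')\ge\dim H_2(\cG_{c'};\QQ)-o(n^2)\ge3\kappa n^2 .
\]

It suffices to show that every sequence of values of $n$ has a subsequence along which Lemma~\ref{lem:super} holds with this $\kappa$. The functions $s\mapsto n^{-2}\,\mathbb E\max\Psi_s$ on $[1,2]$ are convex, uniformly bounded and $\frac12$-Lipschitz. We may therefore assume that they converge uniformly to a convex function $\psi$, with $\psi(1)\ge3\kappa$. Fix $s\in(1,2)$ such that $\psi(s)\ge2\kappa$ and $\psi$ is differentiable at $s$, and put $\rho=-2\psi'(s)$.

Choose $E$ to maximise the variant of $\Psi_s$ in which only non-exceptional triangles are counted. Let $K$ be the set of non-exceptional triangles of $\cT'$ with all edges in $E$. Comparing $E$ with $E\setminus F$, we see that
\begin{equation}\label{eq:expand}
\text{for every $F\subseteq E$, at least $s|F|$ triangles of $K$ have an edge in $F$.}
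\end{equation}
For vertex sets $A,B$, let $e_E(A,B)$ be the number of pairs $(a,b)\in A\times B$ with $ab\in E$.

\begin{lem}\label{lem:quasi}
We have $\rho>0$. Whp $|K|-|E|\ge(2\kappa-o(1))n^2$ and, uniformly over $A,B\subseteq[n]$,
\begin{equation}\label{eq:quasi}
e_E(A,B)=\rho|A||B|+o(n^2).
\end{equation}
\end{lem}

\begin{proof}
For any deterministic function $\omega$, changing one triangle changes $\max_{E'}(t(E')-\omega(E'))$ by at most $1$. By the Bernstein form of the bounded differences inequality~\cite{McD}, this maximum is within $n^{7/4}$ of its mean with probability $1-\exp(-\Omega(n^{3/2}))$.

Call $E'$ \emph{$\zeta$-optimal} if $\Psi_s(E')\ge(\psi(s)-\zeta)n^2$. There are $o(n^2)$ exceptional triangles, so whp $E$ is $o(1)$-optimal, and the bound on $|K|-|E|$ follows.

Fix $\beta>0$. For a small constant $h>0$, whp $\max\Psi_{s\pm h}=(\psi(s\pm h)+o(1))n^2$. Hence every $3\zeta$-optimal set $E'$ satisfies
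\[
\frac{\psi(s)-\psi(s+h)-3\zeta}{h}-o(1)\le\frac{|E'|}{n^2}\le\frac{\psi(s-h)-\psi(s)+3\zeta}{h}+o(1).
\]
Choose $h$ and then $\zeta$ so that both bounds are within $\beta/2$ of $\rho/2$. By supermodularity, the union and the intersection of two $\zeta$-optimal sets are $3\zeta$-optimal. So any two $\zeta$-optimal sets differ in at most $\beta n^2$ edges.

For disjoint $A,B$, put $M_{A,B}=\max_{E'}\big(\Psi_s(E')+\zeta e_{E'}(A,B)\big)$. Since $e_{E'}(A,B)\le n^2/4$, a maximiser is $\zeta$-optimal, and so differs from $E$ in at most $\beta n^2$ edges. Thus
\[ \big|M_{A,B}-\psi(s)n^2-\zeta e_E(A,B)\big|\le\zeta\beta n^2+o(n^2). \]
Whp all of the at most $3^n$ variables $M_{A,B}$ are within $n^{7/4}$ of their means, and these means depend only on $|A|$ and $|B|$. So $e_E(A,B)$ varies by at most $3\beta n^2$ among disjoint pairs of given sizes. Its average over these pairs is $|A||B||E|/\binom n2$.

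As $\beta$ was arbitrary, $|E|=(\rho/2+o(1))n^2$ and \eqref{eq:quasi} holds for disjoint sets. The general case follows by averaging over bipartitions of $A\cap B$. Finally, $|K|=\Omega(n^2)$ and Lemma~\ref{lem:local}(c) give $\rho>0$.
\end{proof}

\subsection{Small cocycles}
A \emph{cochain} is a function $f$ from the oriented edges of $E$ to an abelian group, with $f(uv)=-f(vu)$. It \emph{violates} a $3$-cycle $uvw$ of the graph $E$ if $f(uv)+f(vw)+f(wu)\ne0$. A \emph{coboundary} is a cochain of the form $uv\mapsto h(u)-h(v)$.

\begin{lem}\label{lem:smallcocycle}
There are constants $\delta',\theta>0$ such that whp the following holds. Let $f\ne0$ be a cochain that violates no triangle of $K$ and is supported on at most $\delta'n^2$ edges. Then there is a vertex $v$ such that $f(va)$ takes the same non-zero value for more than $2\theta n$ vertices $a$.
\end{lem}

\begin{proof}
Put $\sigma=1-1/s$ and $\eta=\sigma/8$. Let $F$ be the support of $f$, and let $S$ be the set of triangles of $K$ with an edge in $F$. By \eqref{eq:expand}, $|S|\ge s|F|$. The same inequality holds for some strongly connected component of $S$ and its edges in $F$, and we restrict $S$ and $F$ to such a component.

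Every triangle of $S$ has at least two edges in $F$, so
\[ \cyc\Gamma(S)\ge|S|-|F|\ge\sigma|S|. \]
In particular $\Gamma(S)$ has a cycle. Since $K$ has no exceptional triangles, $|S|>g^3$. If $\delta'$ is small, then by Lemma~\ref{lem:local}(c) we may apply Lemma~\ref{lem:small} to $S$.

By \eqref{eq:expand}, no edge of $F$ is free in $S$. So each triangle of $S$ has at most one free edge, and all but $\eta|S|$ of them have exactly one. Let $J_v\subseteq\lk_S(v)$ be formed by the triangles that have a free edge opposite to $v$. We obtain the graphs $J_v$ from the links by deleting at most $3\eta|S|$ edges in total, and then some pendant edges. Therefore
\[
\sum\nolimits_v\cyc J_v\ge(\sigma-4\eta)|S|=\sigma|S|/2,
\]
while the $J_v$ have at most $|S|$ edges in total.

So some component $J$ of some $J_v$, with $a$ vertices and $b\ge1$ edges, satisfies $b-a+1\ge\sigma b/2$. It contains a cycle, so $a\ge g$, and therefore $b\ge(1+\sigma/3)a$. By Lemma~\ref{lem:links}(a), $a>2\theta n$ for a suitable constant $\theta$. In each triangle of $J$, the cochain $f$ vanishes on the edge opposite to $v$ and is non-zero on the other two. Hence $f$ is constant and non-zero on the vertices of $J$, viewed as edges oriented away from $v$.
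\end{proof}

\subsection{Sprinkling}
\begin{proof}[Proof of Lemma~\ref{lem:super}]
Condition on a set $\cT'$ for which the above conclusions hold. We generate one \emph{global} list of triples, and a \emph{local} list for each vertex. Each triple occurs $\Po(\frac{c-c'}{2n})$ times in the global list and $\Po(\frac{c-c'}{6n})$ times in the local list of each of its vertices, all independently, and the lists are ordered at random. We can couple so that $\cT$ contains $\cT'$ and all listed triples.

Given their lengths, the lists consist of independent uniform samples. Whp the global list has length $\Omega(n^2)$, and every local list has length at least $\sqrt n$.

We start with the complex $Z$ that has edge set $E$ and triangle set $K$, and add listed triples whose edges lie in $E$. At each stage let
\[ U:=C_1(Z;\QQ)/\partial C_2(Z;\QQ), \]
and let $f$ be the $U$-valued cochain that sends each oriented edge to its class. Adding a triangle replaces $U$ by a quotient, and $f$ never violates a triangle of $Z$. If $f$ is a coboundary, then every $1$-cycle is zero in $U$, which means that $H_1(Z;\QQ)=0$. We may therefore change $f$ by coboundaries, and our aim is to make it zero.

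\emph{Step 1: few $3$-cycles are violated.} By \eqref{eq:expand} and Hall's theorem, $\nu(K)=|E|$. By Lemma~\ref{lem:rank}, initially $\dim U\le\xi n^2$ for some $\xi=o(1)$, and we may assume that $\xi\ge1/n$. Go through the global list, adding each triple that is a violated $3$-cycle. Each addition reduces $\dim U$ by one. As long as at least $\sqrt\xi\,n^3$ cycles are violated, each step gives an addition with probability at least $\sqrt\xi$. The list has length $\Omega(n^2)$, so whp only $o(n^3)$ cycles are violated at its end.

\emph{Step 2: $f$ is close to a coboundary.} This is a version of the cone argument of~\cite{MW}. Let $N(v)$ denote the neighbourhood of $v$ in $E$. By \eqref{eq:quasi}, for any set $B$, all but $o(n)$ vertices have $\rho|B|+o(n)$ neighbours in $B$.

Choose a vertex $z$ of degree at least $\rho n/2$ that lies in $o(n^2)$ violated cycles, and put $A=N(z)$. After a change by a coboundary, $f$ vanishes on all edges at $z$. It then vanishes on all but $o(n^2)$ edges within $A$.

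All but $o(n)$ vertices $v$ lie in $o(n^2)$ violated cycles. For such a vertex, $f(va)=f(vb)$ for all but $o(n^2)$ edges $ab$ within $N(v)\cap A$. It follows that $f(va)$ takes a single value $h(v)$ for all but $o(n)$ vertices $a\in N(v)\cap A$. Indeed, otherwise its level sets could be grouped into two sets of linear size, contradicting \eqref{eq:quasi}. Put $h=0$ at the other vertices.

For all but $o(n^2)$ edges $uv$, both ends are vertices of this kind, they have $\Omega(n)$ common neighbours in $A$, and $uv$ lies in $o(n)$ violated cycles. For a suitable common neighbour $a$, we then have
\[ f(uv)=f(ua)-f(va)=h(u)-h(v). \]
After a second change by a coboundary, $f$ is therefore supported on a set $F_0$ of $o(n^2)$ edges. This remains true in all later quotients of $U$.

\emph{Step 3: merging classes in links.} Take $\theta$ from Lemma~\ref{lem:smallcocycle}. Let $V_1$ be the set of vertices that lie in more than $\theta n$ edges of $F_0$, so that $|V_1|=o(n)$. For $v\in V_1$, partition $N(v)$ into classes according to the value of $f(va)$. Call a class \emph{large} if it has at least $\theta n$ elements. As triangles are added, classes can only merge.

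As long as some $v\in V_1$ has two large classes, read unused triples from the local list of $v$. Stop at the first triple $vab$ such that $a$ and $b$ lie in different large classes and $ab\in E\setminus F_0$, and add it to $Z$. Since $f(ab)=0$, this merges the two classes.

By \eqref{eq:quasi}, each triple read is successful with conditional probability at least $\rho\theta^2$. There are at most $1/\theta$ successes at $v$, since each one increases the sum of $\max\{|Q|-\theta n,0\}$ over the classes $Q$ by at least $\theta n$. So the probability that the list of $v$ is exhausted is $o(1/n)$. Whp the procedure ends with at most one large class at each $v\in V_1$.

\emph{Step 4: conclusion.} Let $h'(v)$ be the value of $f$ on the large class at $v$, if $v\in V_1$ and there is such a class, and let $h'(v)=0$ otherwise. Put $f'(uv)=f(uv)-h'(u)+h'(v)$. This cochain violates no triangle of $K$ and is supported on at most $|F_0|+n|V_1|=o(n^2)$ edges. At every vertex, it takes each non-zero value at most $\theta n+|V_1|\le2\theta n$ times. By Lemma~\ref{lem:smallcocycle}, $f'=0$. Hence $H_1(Z;\QQ)=0$.

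By \eqref{eq:quasi}, one component of $Z$ contains all but $o(n)$ vertices. By Lemma~\ref{lem:local}(c) it contains all but $o(n^2)$ triangles of $K$, so by Lemma~\ref{lem:quasi} it has the required properties.
\end{proof}

\section{Constructing walls: proof of Lemma~\ref{lem:walls}}\label{sec:walls}

Let $c<c_*$, and assume the conclusions of Lemmas~\ref{lem:local} and~\ref{lem:links}. The rest of the argument is deterministic. We work in the complex $X$ of Section~\ref{sec:tiles} and put $D=\lfloor g/5\rfloor$, so that $g>4D+6$ for large $n$.

\subsection{Levels}
\begin{definition}
Suppose that each edge at a vertex $v$ has been given a \emph{level} in $\{0,\dots,D\}$. A tile $T$ is \emph{above} $e$ at $v$ if $K_T$ contains $e$ and another edge at $v$ whose level is at least that of $e$. The assignment is a \emph{levelling at $v$} if at most two tiles are above each edge.
\end{definition}

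\begin{lem}\label{lem:levels}
For every vertex $v$ and every edge $e^*$ of $Y$ at $v$, there is a levelling at $v$ with no tile above $e^*$.
\end{lem}

\begin{proof}
Private edges lie in only one tile, and we give them level $0$. Let $A_1$ be the set of edges of $Y$ at $v$. Let $A_{j+1}$ consist of $e^*$ and of those $e\in A_j$ which lie in at least three tiles that each contain another edge of $A_j$. If $A_D=\{e^*\}$, then giving $e$ the level $\max\{j\le D:e\in A_j\}$ proves the lemma.

Suppose instead that $e\in A_D\setminus\{e^*\}$. We grow a tree in $L_v$. From $e$, three tiles lead to edges of $A_{D-1}$. From each edge of $A_j\setminus\{e^*\}$ that we reach, where $j\ge2$, two further tiles lead to edges of $A_{j-1}$. No node is repeated, since $L_v$ has girth at least $2g$. One of the three branches avoids $e^*$. It is a complete binary tree of height $D-2$, whose arcs correspond to distinct tiles.

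At most two of these tiles are not single triangles. Otherwise, three such tiles and the tiles connecting them would form a strongly connected set of at most $6Dg\le g^3$ triangles containing three wheels without common triangles, contrary to Lemma~\ref{lem:local}(a). So one of the four subtrees at depth two uses only single triangles. It is a complete binary tree of height $D-4$ in $\lk_\cT(v)$, which contradicts Lemma~\ref{lem:links}(c).
\end{proof}

\subsection{The walls}
Suppose that a levelling has been chosen at every vertex. A \emph{pattern} on an edge $e=uv$ is a map from the set of tiles containing $e$ to $\{u,v\}$. It records which corner of each tile is cut off by a wall through $e$. A pattern is \emph{admissible} if, whenever two tiles are above $e$ at the same end, it takes different values on them.

This gives at most two constraints, so admissible patterns exist. Exchanging the values $u$ and $v$ preserves admissibility. Hence any given tile is mapped to $u$ by exactly half of the admissible patterns.

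For a suitable integer $q$, we can thus place $2q$ \emph{marks} on each edge, and label them so that all admissible patterns on that edge occur equally often. Consider a tile $T$ and a vertex $v\in V(T)$. Each edge of $K_T$ at $v$ has exactly $q$ marks whose pattern maps $T$ to $v$. Group these marks arbitrarily into $q$ \emph{junctions}, each containing one mark from each such edge. We call $v$ the \emph{pivot} of these junctions.

The marks and junctions form a finite bipartite graph, in which a mark on $e$ is adjacent to exactly one junction of each tile containing $e$. Map this graph to $X$ by sending marks to midpoints of edges, junctions to cone points, and arcs to the altitudes of sectors. The universal cover of a component is a tree, and any lift $W\to\tX$ of such a tree is called a \emph{wall}.

We carry out this construction once for each edge $e^*$ of $Y$, choosing the levellings so that no tile is above $e^*$ at either end. This gives finitely many $G$-orbits of walls. Since all patterns on a private edge are admissible,
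\begin{equation}\label{eq:rich}
\text{every pattern on every edge of $\tX$ occurs at a mark of some wall.}
\end{equation}

Consider a path in a wall that starts and ends at marks. Let $e_0,\dots,e_k$ be the edges carrying its marks, and let $T_1,\dots,T_k$ be the tiles of its junctions. Then $e_{i-1}\ne e_i$ and $T_i\ne T_{i+1}$. The edges $e_{i-1}$ and $e_i$ meet at the pivot, and span an equilateral triangle $\Delta_i\subseteq T_i$. Glue copies of $\Delta_1,\dots,\Delta_k$ along $e_1,\dots,e_{k-1}$. We call the resulting disc $P$ a \emph{strip} of the wall.

\begin{lem}\label{lem:strip}
Every strip $P$ is a convex hyperbolic polygon, in which each vertex of each $\Delta_i$ is a corner of angle less than $\pi$. The natural map $P\to\tX$ is an isometric embedding.
\end{lem}

\begin{proof}
Suppose that $e_{i-1},e_i,e_{i+1}$ all contain $v$. Then the pattern on $e_i$ maps both $T_i$ and $T_{i+1}$ to $v$, so these tiles are not both above $e_i$ at $v$. Hence one of $e_{i-1},e_{i+1}$ has strictly smaller level at $v$ than $e_i$.

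Along a run of consecutive edges containing $v$, the levels therefore decrease strictly after the first step that is not a strict increase. So the run has at most $2D+2$ edges, and at most $2D+3$ triangles meet at any corner of $P$. The angle there is at most $(2D+3)\cdot2\pi/g<\pi$. A hyperbolic disc with geodesic sides and such angles is a convex polygon.

The map to $\tX$ is locally injective at each interior point of $P$. So it sends the circle of directions at that point to an embedded cycle of length $2\pi$ in the link of the image. The link is a graph with no shorter cycle, so opposite directions remain at distance $\pi$. Thus segments in the interior of $P$ map to local geodesics, which in $\tX$ are geodesics. The claim follows by continuity.
\end{proof}

Fix a wall $W$, and call an edge \emph{cut} if it carries a mark of $W$. By Lemma~\ref{lem:strip}, distinct marks of $W$ lie on distinct edges, and distinct junctions lie in distinct tiles. So in each tile, either no edge is cut, or the cut edges are exactly those at the pivot. In particular, each cycle in a tile has an even number of cut edges. Since $\tX$ is simply connected, there is a function $\phi$ from the vertices to $\{\pm1\}$ that changes sign exactly across the cut edges. This is the bipartition associated with $W$.

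Let $N$ be the union of the cut edges and the closed sectors with cut base. Unless $N$ is a single edge, any two of its points lie in a common strip, and each strip stays within bounded distance of the cut edges. So the set of cut edges is quasiconvex. The fundamental group of the finite graph covered by $W$ acts on this set with finitely many orbits. Thus Theorem~\ref{thm:sageev} applies, and $G$ acts cocompactly on a $\mathrm{CAT}(0)$ cube complex.

\subsection{The action is free}
Let $N'$ be the union of the vertices, the uncut edges, and the closed sectors with uncut base, so that $\tX=N\cup N'$. Give each cone point the common sign of the non-pivot vertices of its tile. Then $\phi$ extends to a locally constant function on $N'$. Lemma~\ref{lem:strip} also shows the following.
\begin{itemize}
\item[($*$)] If $x,y\in N$, then the open geodesic segment $(x,y)$ contains no vertex, and meets an uncut edge only if it runs along it.
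\end{itemize}

\begin{lem}\label{lem:separate}
For every bi-infinite geodesic $\ell$ in $\tX$, there is a wall such that $\ell\cap N$ is bounded and $\phi$ has opposite signs on the two ends of $\ell$.
\end{lem}

\begin{proof}
We find a wall and points $a<x<b$ on $\ell$ with $x\in N$ and $\phi(a)\ne\phi(b)$, such that each of $a,b$ is a vertex or a transversal crossing of an uncut edge. By ($*$), the rays beyond $a$ and $b$ then avoid $N$, so they have the signs $\phi(a)$ and $\phi(b)$.

\emph{Case 1: $\ell$ runs along an edge.} Then it contains the whole edge. Take any wall that cuts this edge, and let $a,b$ be its ends.

\emph{Case 2: $\ell$ contains a vertex $a$ but no edge.} After $a$, the geodesic enters the open cone of a tile $T$. Let $b$ be the point where it first returns to $K_T$. Edges are geodesics and geodesics are unique, so $b$ does not lie on an edge at $a$. Since $K_T$ is complete, $b$ is an interior point of an edge that does not contain $a$. By \eqref{eq:rich}, some wall has pivot $a$ in $T$. Then $\phi(a)\ne\phi(b)$, and the points of $\ell$ just after $a$ lie in $N$.

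\emph{Case 3: $\ell$ contains no vertex.} Then it crosses a sequence of edges $e_i$ ($i\in\ZZ$), and passes through a tile $T_i$ between $e_{i-1}$ and $e_i$. As $\ell$ is a geodesic, $e_{i-1}\ne e_i$ and $T_i\ne T_{i+1}$. If every three consecutive edges had a common vertex, then all the $e_i$ would contain the same vertex, and $\ell$ would be bounded. So for some $i$ we can write $e_i=uv$ with $u\notin e_{i-1}$ and $v\notin e_{i+1}$.

By \eqref{eq:rich}, some wall through $e_i$ has pivot $u$ in $T_i$ and pivot $v$ in $T_{i+1}$. Then $e_{i-1}$ is uncut and has sign $\phi(v)$, while $e_{i+1}$ is uncut and has sign $\phi(u)$. Let $a,x,b$ be the crossings with $e_{i-1},e_i,e_{i+1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:walls}]
Let $1\ne\gamma\in G$. Since $G$ acts freely and cocompactly on $\tX$, the element $\gamma$ translates along an axis $\ell$. Take a wall $W$ from Lemma~\ref{lem:separate}, and let $z$ be a vertex of a closed sector or edge that meets $\ell$. There is $k_0$ such that $\phi(\gamma^kz)$ has one value for $k\ge k_0$ and the other for $k\le-k_0$.

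So the walls $\gamma^jW$ with $|j|\le k-k_0$ all separate $\gamma^{-k}z$ from $\gamma^kz$. Their bipartitions are distinct, since their last sign changes along the orbit of $z$ occur at different places. Hence $\gamma$ has unbounded orbits in the cube complex, and in particular fixes no point.
\end{proof}

\section{Property (T): proof of Lemma~\ref{lem:T}}\label{sec:T}

As in~\cite{HKP21}, we use \.Zuk's criterion~\cite{Z}: a finite connected pure $2$-complex has a fundamental group with property~(T) if the normalised adjacency matrix of each link has second largest eigenvalue less than $1/2$. We first pass to an almost regular subcomplex, in the spirit of Coja-Oghlan's core of a sparse random graph~\cite{CO}.

Let $\beta=10^{-7}$. Call a pair \emph{irregular} if the number of triangles containing it is not in $[0.9c,1.1c]$. For large $c$, whp at most $\beta n^2/2$ pairs are irregular.

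We build a set $F$ of pairs, starting from $F=\emptyset$. Let $H$ be the set of vertices in at least $n/1000$ pairs of $F$, and call a triangle \emph{alive} if it has no edge in $F$ and no vertex in $H$. As long as some pair outside $F$ with no end in $H$ is irregular or lies in fewer than $0.8c$ alive triangles, add it to $F$. Note that $F$ has maximum degree at most $\lceil n/1000\rceil$.

Suppose that $|F|$ reaches $\lceil\beta n^2\rceil$, so that $|H|\le n/4000$. At least half of the pairs in $F$ are not irregular. Each of these lies in at least $0.1c$ triangles that have a second edge in $F$ or their third vertex in $H$. So there are at least $c|F|/60$ such triangles.

For a fixed set $F$, there are at most $0.003n|F|$ candidates for these triangles. By the Chernoff bound, the probability that so many of them are present is at most $2^{-c|F|/60}$. For large $c$, a union bound over the at most $2^{n^2}$ sets $F$ shows that whp the process stops earlier.

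Let $Z$ be generated by the triangles that are alive at the end. Its edges are all pairs outside $F$ that avoid $H$, and each lies in at least $0.8c$ triangles of $Z$. So $Z$ is connected, and $f_2(Z)\ge f_1(Z)+n^2$ for large $c$.

There is an absolute constant $C'$ such that, with probability $1-O(n^{-2})$, the subgraph of $G(n-1,c/n)$ induced by the vertices of degree at most $2c$ has second adjacency eigenvalue at most $C'\sqrt c$~\cite{FO,LLV}. Whp this holds for all links of $\cG$. Each link of $Z$ is obtained from an induced subgraph of such a graph by deleting a graph of maximum degree at most $0.3c$. By interlacing and Weyl's inequality, its second adjacency eigenvalue is at most $C'\sqrt c+0.3c<0.4c$. Its minimum degree is at least $0.8c$, so its second normalised eigenvalue is less than $1/2$.\qed

\section{Concluding remarks}\label{sec:conc}

\subsection{Larger probabilities}
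The subcomplex in Lemma~\ref{lem:super} is still present when $p$ increases, and its graph has $\Omega(n^3)$ cycles of length three. For $p\le n^{-1/2-\eps}$, a fixed $3$-cycle is whp not contractible~\cite{BHK}, so whp only $o(n^3)$ of them are. Hence local indicability fails whp throughout the range $(c_2+\eps)/n\le p\le n^{-1/2-\eps}$.

\subsection{Coherence beyond $c_*$}
We expect that $G$ is incoherent for every $c>c_2$. We have shown that $b_2^{(2)}(G)>0$ in this whole range, but Theorem~\ref{thm:FLS}(b) needs $G$ to be virtually RFRS. For large $c$ this fails because of the subgroup in Theorem~\ref{thm:cube}(b), so a different argument is needed.

\subsection{The next transition}
Is there a single constant below which $G$ is cubulated and above which it has an infinite subgroup with property~(T)? The constant $c_*$ enters only through Lemma~\ref{lem:levels}, and we see no reason for it to be optimal.

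\subsection{Non-uniform complexes}
The walls of Section~\ref{sec:walls} are defined for tiles of any size, and a hyperedge is a natural tile. It would be interesting to find the analogues of $c_2$ and $c_*$ in the model of~\cite{CDKS} when hyperedges of size $k+1$ have probability $\Theta(n^{1-k})$.

\appendix
\section{Proofs of auxiliary results}\label{app}

\subsection{Proof of Lemma~\ref{lem:local}}
Order a strongly connected set $S$ so that each triangle after the first shares an edge with an earlier one. Call a step \emph{closing} if it adds no vertex. There are $|S|+2-|V(S)|$ closing steps. A closing step whose triangle has $i$ old edges increases $\cyc\Gamma$ by $i-1$, and the other steps leave it unchanged.

For $m\le g^3$ and $k\le m+2$, the expected number of sets of $m$ triangles on $k$ vertices is at most $n^kk^{3m}p^m=n^{k-m+o(1)}$. Taking $k<m$ gives the first claim of (a). Taking $k\le m+1$, and then $k=m=4$, gives (b).

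So there are at most two closing steps. Before the first, the graph is chordal and all its $3$-cycles are filled, so the first closing step has $i\le2$. To reach cycle rank three, it must add a triangle $vxy$ with a single new edge $xy$, and the second closing step must fill an existing $3$-cycle. Non-closing steps create no unfilled $3$-cycles, so this cycle is $xyz$, where $vxzy$ was a $4$-cycle before the first closing step. By chordality $vz$ was an edge, so $vxz,vyz\in S$. Thus $S$ contains a tetrahedron boundary.

Cycle rank two needs two closing steps, so $|V(S)|=|S|$. If $|S|\le4$, this again forces a tetrahedron boundary. Part (c) follows from the inequalities of Chebyshev and Cauchy--Schwarz.\qed

\subsection{Proof of Lemma~\ref{lem:links}}
Let $x>1$ and $eca\le2xn$. The expected number of $a$-sets that span at least $xa$ edges, in all links together, is at most
\[ n\left(\frac{en}a\right)^a\left(\frac{eca}{2xn}\right)^{xa}. \]
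Summing over $a$, with $x=1+\sigma$ and with $x=10$, gives (a) and (b).

For (c), suppose that a link contains a complete binary tree of height $k=\lfloor g/5\rfloor-4$ with root $x$. Consider the breadth-first search tree of depth $k$ from $x$. At most two other edges join its vertices, since three would give a strongly connected set $S$ with $|V(S)|<|S|\le6k+3$. So the search tree contains a complete binary tree of height $k-2$, and hence one of height $k-3$ that is directed away from $x$.

Fix $c'\in(c,c_*)$. The search tree is dominated by a Galton--Watson tree with offspring distribution $\Po(c')$. The probability $q_j$ that the root of the latter is the root of a complete binary tree of height $j$ satisfies $q_0=1$ and $q_{j+1}=\mathbb P(\Po(c'q_j)\ge2)$. Since $c'<c_*$, this recursion has no positive fixed point, so $q_j\to0$. As $q_{j+1}\le(c'q_j)^2/2$, we get $q_j\le\exp(-\Omega(2^j))$. The probability that (c) fails is therefore at most $n^2(k+1)4^kq_{k-3}+o(1)=o(1)$.\qed

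\subsection{Proof of Lemma~\ref{lem:small}}
The distinction between heavy and light vertices below follows the treatment of small cores in~\cite{ALLM}. Let $m=|S|$ and $\vartheta=(m/n^2)^{1/3}$. Call a vertex \emph{heavy} if it lies in more than $\vartheta n$ edges of $E(S)$, and \emph{light} otherwise. The set $H$ of heavy vertices has size at most $6m/(\vartheta n)=6\vartheta^2n$.

Explore $S$ from one of its edges, processing edges in the order of their discovery. When processing $e$, list one at a time the triangles $e\cup\{a\}$ of $S$ that have not yet been listed, and discover their edges. Such a step is
\begin{itemize}
\item of \emph{type 1} if both ends of $e$ are heavy;
\item of \emph{type 2} if it is not of type 1, and $a$ is heavy or is joined to a light end of $e$ by an edge that has already been discovered;
\item of \emph{type 3} otherwise.
\end{itemize}
Let $k_1,k_2$ be the numbers of steps of types 1 and 2, and let $k=k_1+k_2$. We first show that whp $k\le\eta m/4$ for all $S$ in question.

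Since $\vartheta n\ge n^{1/3}$, there are at most $e^m$ choices for $H$. There are at most $n^2$ choices for the first edge. The triangles of type 1 can be chosen as an unordered set from at most $|H|^2n/2\le18\vartheta mn$ candidates, in at most $e^{18m}(\vartheta n)^{k_1}$ ways. This set determines all steps at edges with two heavy ends. There are at most $2^{5m}$ choices for the numbers of steps at the other edges and for their types. Finally, $a$ can be chosen in at most $|H|+2\vartheta n\le8\vartheta n$ ways in a step of type 2, and in at most $n$ ways in a step of type 3.

Multiplying by $p^m$, the expected number of sets of size $m$ with $k>\eta m/4$ is at most $n^2(C\vartheta^{\eta/4})^m$, where $C$ depends only on $c$. For $m\le n$ we have $\vartheta\le n^{-1/3}$, so the sum over $M\le m\le n$ is $o(1)$ if $M\ge36/\eta$. The sum over $n<m\le\delta n^2$ is $o(1)$ if $C\delta^{\eta/12}\le1/2$.

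Now assume that $k\le\eta m/4$. Count the edges that have two light ends and lie in exactly one listed triangle. A step of type 3 increases this count by at least one, and any other step decreases it by at most three. So $S$ has at least $m-4k\ge(1-\eta)m$ free edges.

For the second claim, let $S'$ be the set of triangles listed so far, and consider
\[ \cyc\Gamma(S')+\sum\nolimits_{v\in H}\chi(\lk_{S'}(v)). \]
When only the first edge is present, we interpret this as the number of its heavy ends, which is at most $2$. In a step of type 3, either two edges are new and neither term changes, or $a$ was already joined to a heavy end of $e$ and the two terms change by $+1$ and $-1$. Any other step increases the quantity by at most $3$. Every graph $J$ has $\chi(J)\ge-\cyc J$, so
\[ \cyc\Gamma(S)-\sum\nolimits_v\cyc\lk_S(v)\le3k+2\le\eta m, \]
as required.\qed

\subsection{Proof of Lemma~\ref{lem:rank}}
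The link between rank and matchings in locally tree-like graphs is due to Bordenave, Lelarge and Salez~\cite{BLS}. We combine it with L\"uck's integrality argument~\cite{Lu}.

Fix a large constant $\Delta$. Delete from $S$ the exceptional triangles and those with an edge of degree greater than $\Delta$. By Lemma~\ref{lem:local}, this removes $O(n^2/\Delta)$ triangles. For the remaining set $S'$, the graph $\Gamma(S')$ has $N=O(n^2)$ nodes, maximum degree at most $\Delta$, and girth greater than $g$.

Let $A$ be the symmetric signed adjacency matrix of $\Gamma(S')$ with off-diagonal block $\partial_{S'}$, so that its nullity is $N-2\rank\partial_{S'}$. Let $\mu(x)=\sum_j(-1)^jm_jx^{N-2j}$, where $m_j$ counts the matchings of size $j$ in $\Gamma(S')$. The roots of $\mu$ are real and lie in $[-2\Delta,2\Delta]$~\cite{HL}, as do the eigenvalues of $A$.

Since there are no short cycles, $\det(xI-A)$ and $\mu(x)$ have the same coefficients of $x^{N-j}$ for $j\le g$. So their roots have the same first $g$ power sums. As $g\to\infty$, polynomial approximation shows that the sums of any fixed continuous function over the two multisets of roots differ by $o(N)$.

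Zero is a root of $\mu$ of multiplicity $N-2\nu(S')$. The product of the other roots is a non-zero integer, so at most $N\log(2\Delta)/\log(1/\tau)$ of them lie in $[-\tau,\tau]$. Apply the previous paragraph to the function $\max\{1-|x|/\tau,0\}$. This gives
\[
N-2\rank\partial_{S'}\le N-2\nu(S')+\frac{N\log(2\Delta)}{\log(1/\tau)}+o(N).
\]
Letting first $\tau\to0$ and then $\Delta\to\infty$ proves the lemma.\qed

\end{document}
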